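\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\ti}{\tilde}
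\newcommand{\ini}{\mathrm{in}}
\newcommand{\fin}{\mathrm{fin}}

\begin{document}

\title[Skein presentations of rings]{Skein presentations of rings: a noetherian Boone--Higman theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated division ring has solvable word problem if and only if it embeds in a simple principal ideal domain that is finitely presented as a ring. The domain is defined by finitely many linear skein relations, chosen so that its canonical representation is faithful. We then give two classes of examples. The first consists of finitely presented central simple noetherian algebras that fail the Nullstellensatz and do not stay noetherian under extension of the base field. The second places every computable field in the centre of a finitely presented noetherian ring.
\end{abstract}
\maketitle

\section*{Introduction}

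Higman characterised the finitely generated subgroups of finitely presented groups \cite{Hig}. Boone and Higman asked whether a solvable word problem is exactly what is needed to make the larger group simple \cite{BH}, and a positive answer has recently been announced \cite{OAI1}. This article treats the corresponding problem for division rings. We find that the larger ring can be taken simple and also noetherian.

\medskip{\bf Finitely presented noetherian rings.}
Hilbert's theorems give a finitely generated commutative $k$-algebra $R$ two basic properties. It is {\it stably noetherian}: $R\ot_kK$ is noetherian for every field extension $K/k$. It also satisfies the {\it Nullstellensatz}, whose main clause says that the endomorphisms of a simple module are algebraic over $k$. Both properties persist for Weyl algebras, enveloping algebras of finite-dimensional Lie algebras, and polycyclic group algebras \cite{MR}. It is an old problem to decide how far they extend among noetherian algebras, see the appendix of \cite{GW}.

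Resco and Small found a finitely generated noetherian algebra of positive characteristic that is not stably noetherian \cite{RS}. Bell found such algebras over countable algebraically closed fields of positive characteristic \cite{Bel}. The Resco--Small algebra is not finitely presented. Whether a {\it finitely presented} noetherian algebra must be stably noetherian is a question usually attributed to Goodearl and Stafford. See \cite{Rog2} for positive results, and \cite{Rog1} for the failure of the stronger property in which $K$ is any commutative noetherian algebra. To our knowledge this question and the Nullstellensatz have both remained open for finitely presented noetherian algebras.

\medskip{\bf Division rings.}
A division ring that is finitely generated as a division ring is usually far from being finitely generated as an algebra \cite{GL}, although an infinite-dimensional division algebra that is algebraic and finitely generated over its centre has been announced \cite{OAI2}. To place a division ring in a finitely presented ring, finitely many relations must produce all of its inverses. Our noetherian rings have the form $N[t^{\pm1};\theta]$ with $N$ a division ring. Hence the relations must also invert every non-zero element of the machinery that produces the inverses.

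\medskip{\bf Skein relations.}
Our construction has parallels with the work of Brothier and Seelig on forest-skein groups \cite{BS}, see also \cite{Bro}. There a finite set of skein relations between trees is imposed in every context. The monoid of pointed trees acts through its pointed carets, and this gives a canonical action of the resulting groups. Finite presentation comes from the diagrams, while simplicity is equivalent to faithfulness of the canonical action. In our rings, averaging operators are analogous to pointed carets and linear equations to skein relations. We obtain faithfulness by programming the kernel of the canonical representation into the skein relations themselves. We use the terminology of \cite{BS} but none of its theorems.

\medskip{\bf Content of the article and main results.}
Section \ref{sec:prelim} collects facts on ranks of matrices over division rings. In Section \ref{sec:skein} we introduce linear skein presentations and show that they can enforce any recursively enumerable list of linear equations. In Section \ref{sec:model} we extend a division ring $E$ to a division ring $E^+$ containing a generic solution of the skein relations. Section \ref{sec:contraction} proves the main estimate:

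\begin{center}{\bf The operation $E\mapsto E^+$ is a contraction.}\end{center}

Here the distance compares ranks of matrices. Since ranks are integers, the iterates converge at a known speed to a limit with solvable word problem. In Section \ref{sec:faithful} we feed this solution back into the skein presentation and obtain our main result.

\begin{mainthm}[Section \ref{sec:faithful}]\label{main}
Let $\Delta$ be a division ring that is finitely generated as a division ring. The following are equivalent:
\begin{enumerate}
\item $\Delta$ has solvable word problem.
\item $\Delta$ embeds in a finitely presented ring.
\item $\Delta$ embeds in a finitely presented ring $R$ that is a simple principal ideal domain.
\end{enumerate}
In (3) one can take $R=N[t^{\pm1};\theta]$, where $N\supset\Delta$ is a division ring and $\theta$ is an automorphism of $N$ fixing $\Delta$ pointwise. One can moreover arrange that $R$ and $\Delta$ have the same centre.
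\end{mainthm}

Finite presentation is meant over $\Z$, and the characteristic is arbitrary. In Section \ref{sec:examples} we answer the two questions above in the negative.

\begin{maincor}\label{cor:noetherian}
For every finitely generated field $k$ there is a finitely presented $k$-algebra $R$ that is a simple principal ideal domain with centre $k$ and satisfies:
\begin{enumerate}
\item $R\ot_kK$ is neither left nor right noetherian whenever $K/k$ has infinite transcendence degree; and
\item some simple $R$-module has an endomorphism that is transcendental over $k$.
\end{enumerate}
\end{maincor}

If we allow a larger centre, then algebraic extensions already suffice.

\begin{maincor}\label{cor:centre}
Every computable field embeds in the centre of a finitely presented ring that is a simple principal ideal domain. In particular, there is a finitely presented noetherian $\Q$-algebra $R$ for which $R\ot_\Q\overline\Q$ is neither left nor right noetherian.
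\end{maincor}

\medskip{\bf Earlier ideas and a remaining question.}
Imposing relations on a copy of an object and pulling them back with a stable letter is a device of Ol'shanskii and Sapir \cite{OS}. Running a machine inside a module is in the tradition of Kharlampovich \cite{Kha}. Our use of the recursion theorem is modelled on the fixed-point tilings of Durand, Romashchenko, and Shen \cite{DRS}. We rely throughout on Cohn's theory of free fields. We have not met the canonical model or the contraction estimate elsewhere.

Our rings $R$ are not division rings. We do not know whether an infinite division ring can be finitely presented as a ring.

\section{Division rings and ranks}\label{sec:prelim}

\medskip{\bf Conventions.}
Rings, subrings, and morphisms are unital. A {\it principal ideal domain} is a domain whose left and right ideals are all principal. We write $Z(A)$ for the centre of $A$, and $\Frac A$ for the division ring of fractions of an Ore domain $A$. If $E$ is a division ring with centre $k$ and $\xi$ is a family of central indeterminates, then $E(\xi)=\Frac E[\xi]$. It has centre $k(\xi)$ and contains $E\ot_kk(\xi)$.

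A countable division ring is {\it computable} if its elements are named by integers in such a way that the operations are computable and equality is decidable. A finitely generated division ring has {\it solvable word problem} if one can decide whether a rational expression in the generators is defined, and if so whether it is zero. This is the same as being computable. The fractions of a computable Ore domain form a computable division ring, since common multiples can be found by search.

\subsection{Skew group rings}

Let $H$ be a group with a finite subnormal series whose factors are torsion-free abelian, acting on a division ring $U$. The skew group ring $U\rtimes H$ is obtained from $U$ by crossed products with torsion-free abelian groups, so it is an Ore domain.

For finite $F\subset H$ let $V_F=\bigoplus_{g\in F}gU$. Given a $p\times q$ matrix $A$ over $U\rtimes H$, let $A_F:V_F^q\to V_F^p$ be left multiplication by $A$ followed by the coordinate projection. This is a matrix over $U$. For $g\in H$ the matrix $g_F$ has entries $0$ and $1$. For $u\in U$ the matrix $u_F$ is diagonal with entries $g^{-1}\cdot u$, $g\in F$. The next lemma is well known, see \cite{Ele} for ranks defined as in item (2).

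\begin{lemma}\label{lem:skew}
\begin{enumerate}
\item If $H$ acts faithfully on $Z(U)$, then $\Frac(U\rtimes H)$ has centre $Z(U)^H$.
\item If $F$ runs through a left F{\o}lner sequence of $H$, then the rank of $A$ over $\Frac(U\rtimes H)$ is $\lim_F\rk(A_F)/|F|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a non-zero ideal of $U\rtimes H$ choose a non-zero element with support of least size. We may assume that its support contains $1$. Its commutators with $Z(U)$ have smaller support and so vanish. By faithfulness the element lies in $U$. Hence $U\rtimes H$ is simple. If $z$ is central in $\Frac(U\rtimes H)$, then $\{r\in U\rtimes H:zr\in U\rtimes H\}$ is a non-zero ideal, so $z\in U\rtimes H$. Since $z$ commutes with $Z(U)$ it lies in $U$, and the result follows.

(2) Let $r$ be the rank of $A$. By the F{\o}lner property $\rk A_F=\dim AV_F^q+o(|F|)$. Some $r$ columns of $A$ are independent, so $\dim AV_F^q\geqslant r|F|$. By the Ore condition there is a matrix $B$ over $U\rtimes H$ with $q-r$ independent columns and $AB=0$. There is $F'\subset F$ of size $|F|-o(|F|)$ with $BV_{F'}^{q-r}\subset V_F^q$. Therefore $\dim AV_F^q\leqslant q|F|-(q-r)|F'|=r|F|+o(|F|)$.
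\end{proof}

\subsection{Free extensions}

Let $L$ be a division ring with centre $K$ and let $X$ be an infinite set. We write $L_K\la X\ra$ for the coproduct of the $K$-algebras $L$ and $K\la X\ra$. Its part of degree one in a single variable is $L\ot_KL$. A matrix over it is {\it linear} if its entries have degree at most one. The {\it inner rank} of a $p\times q$ matrix is the least $r$ for which it is the product of a $p\times r$ and an $r\times q$ matrix. A square matrix is {\it full} if its inner rank is its size.

\begin{theorem}[{Cohn, \cite[Chapters 4--6]{Coh1} and \cite[Chapter 7]{Coh2}}]\label{theo:Cohn}
\begin{enumerate}
\item Universally inverting the full matrices over $L_K\la X\ra$ gives a division ring $U$ that contains $L_K\la X\ra$ and has centre $K$. The rank over $U$ of a matrix over $L_K\la X\ra$ is its inner rank.
\item If a linear $n\times n$ matrix $M$ is not full, then there are $P,Q\in\mathrm{GL}_n(L)$ such that $PMQ$ has an $\alpha\times\beta$ block of zeros with $\alpha+\beta>n$.
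\item (Specialisation lemma.) If $K$ and $[L:K]$ are infinite, then every full matrix becomes invertible under some substitution $X\to L$.
\end{enumerate}
\end{theorem}

We call $U$ the {\it free extension} of $L$ by $X$. By item (1), every ring automorphism of $L_K\la X\ra$ extends uniquely to $U$, and ranks do not change when $X$ is enlarged. The following is a version with coefficients of the Fortin--Reutenauer formula \cite{FR}.

\begin{lemma}\label{lem:min}
Let $M=M_0+\sum_jM_jz_j$ be a $p\times q$ matrix, where the $z_j\in X$ are distinct, $M_0$ has entries in $L$, and the other $M_j$ have entries in $K$. Then
$$\rk_UM=\min_{P,Q}\big(\codim P+\codim Q+\rk_L(PM_0Q)\big).$$
Here $P\subset K^p$ and $Q\subset K^q$ run over the spaces of rows and of columns with $PM_jQ=0$ for all $j\geqslant1$, and $PM_0Q$ is formed using bases of $P$ and $Q$.
\end{lemma}

\begin{proof}
Completing the bases of $P$ and $Q$ gives the inequality $\leqslant$. Let $r=\rk_UM$. If $r=\min(p,q)$, then we get equality by taking one of $P,Q$ to be zero and the other to be the whole space.

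Otherwise enlarge $M$ to a square matrix of size $n=p+q-r-1$ by filling the new positions with distinct new variables. Its rank is at most $r+(n-p)+(n-q)=n-1$. By Theorem \ref{theo:Cohn}(2) there are $L$-spaces of rows $u$ and of columns $v$, of dimensions $\alpha$ and $\beta$ with $\alpha+\beta>n$, that pair to zero through the enlarged matrix. Both spaces are non-zero. The coefficients of the new variables show that $u_i=0$ for $i>p$ and $v_i=0$ for $i>q$. Hence $uMv=0$.

Expand $u=\sum e_iu^{(i)}$ and $v=\sum v^{(i)}e_i$ in a $K$-basis $(e_i)$ of $L$. The coefficient of $z_j$, which lies in $L\ot_KL$, gives $u^{(i)}M_jv^{(i')}=0$ for all $i,i'$. Let $P$ and $Q$ be the $K$-spans of all the $u^{(i)}$ and of all the $v^{(i)}$. Their $L$-spans contain the rows $u$ and the columns $v$, and $uM_0v=0$. Thus $\rk(PM_0Q)\leqslant(\dim P-\alpha)+(\dim Q-\beta)$. The expression in the statement is then at most $p+q-\alpha-\beta\leqslant r$.
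\end{proof}

\begin{lemma}\label{lem:computable}
Suppose that $L$ is computable, $K$ is a recursively enumerable subset of $L$, both $K$ and $[L:K]$ are infinite, and $X$ is countable. Then $U$ is computable, uniformly in these data.
\end{lemma}

\begin{proof}
We name elements of $U$ by rational expressions. The usual linearisation, which adds an unknown and an equation for each subexpression, turns a defined expression into a square matrix $M$ as in Lemma \ref{lem:min}. It is invertible if and only if the expression is non-zero. Search simultaneously for a substitution $X\to L$ making $M$ invertible and for subspaces $P,Q$ showing that $M$ is singular. Exactly one search succeeds, by Theorem \ref{theo:Cohn}(3) and Lemma \ref{lem:min}.
\end{proof}

\section{Pointed trees and linear skein relations}\label{sec:skein}

\begin{center}{\bf Until Section \ref{sec:converse} we fix a finitely generated division ring $\Delta$ with solvable word problem.}\end{center}

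Let $d_1,\dots,d_r$ generate $\Delta$ and put $k=Z(\Delta)$. Membership in $k$ is decidable, as it means commuting with the $d_j$.

\subsection{Pointed carets as operators}

Put $\ell=32$ and let $\Sigma=\{0,1,\vdash,\dashv\}$ be an alphabet with four letters. Let
$$\cF=\Z\la d_1,\dots,d_r,x_1,\dots,x_{17}\ra$$
be the free ring. Its elements of degree at most one are called {\it affine forms}. We give the variables $x_1,\dots,x_{17}$ the second names
$$\tau,\ \bar\tau,\ s,\ \bar s,\ (\omega_a)_{a\in\Sigma};\qquad \tau',\ \bar\tau',\ s',\ \bar s',\ (\omega'_a)_{a\in\Sigma};\qquad y.$$
For $a\in\Sigma$ define an additive operator on $\cF$ by
$$P_a(f)=\sum_{j=0}^{\ell-1}\tau^js\,\omega_a\,f\,\bar s\,\bar\tau^j,$$
and define $P'_a$ in the same way using the primed variables. For a word $w=a_1\cdots a_n$ put $P_w=P_{a_1}\circ\dots\circ P_{a_n}$, and similarly for $P'_w$. In the language of \cite{BS}, the letters are the pointed carets and the words are the narrow pointed trees.

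A {\it marked division ring} is a pair $(E,c)$, where $E\supset\Delta$ is a division ring with centre $k$ and $[E:k]=\infty$, and $c\in E^{17}$. For $f\in\cF$ we write $f(c)\in E$ for the value of $f$ at $d_j\mapsto d_j$, $x_i\mapsto c_i$.

\subsection{Skein presentations}

Introduce an unknown $[w,w']$ for each pair of words $w,w'\in\Sigma^*$. Its {\it length} is $|w|+|w'|$. There are
$$m_n=(n+1)4^n$$
unknowns of length $n$. A {\it skein relation of length $n$} is a formal equation
\begin{equation}\label{eq:skein}
\sum_{|w|+|w'|=n}\gamma_{w,w'}[w,w']=\gamma
\end{equation}
in which $\gamma$ and the $\gamma_{w,w'}$ are affine forms. To {\it grow} it by a pair of words $(u,u')$ is to replace each $[w,w']$ by $[uw,u'w']$.

\begin{definition}
A {\it skein presentation} $\cS$ is a finite set of skein relations of length at least $50$, together with words $\nu_1,\dots,\nu_{17}$ such that the relations $[\nu_i,\varnothing]=x_i$ belong to $\cS$.

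We write $\cS_n$ for the finite system of all relations of length $n$ obtained by growing those of $\cS$. A marked division ring $(E,c)$ is {\it admissible} if, for each $n$, the system $\cS_n(c)$ obtained by evaluating the coefficients at $c$ has a solution in $E$.
\end{definition}

Given $\cS$, let $\Theta$ be the endomorphism of $\cF$ with $\Theta(d_j)=d_j$ and $\Theta(x_i)=P_{\nu_i}(y)$.

\begin{definition}
The {\it skein ring} $\Gamma_\cS$ is the quotient of $\cF$ by the following finitely many relations.
\begin{itemize}
\item[(R1)] $\tau\bar\tau=1$.
\item[(R2)] Each of $x_1,\dots,x_8$ commutes with each of $x_9,\dots,x_{16}$. These sixteen variables commute with every $d_j$ and every $\Theta(x_i)$.
\item[(R3)] $P_a(1)=P'_a(1)=1$ for all $a\in\Sigma$.
\item[(R4)] $\sum\Theta(\gamma_{w,w'})\,P_wP'_{w'}(y)=\Theta(\gamma)$ for each relation (\ref{eq:skein}) of $\cS$.
\end{itemize}
\end{definition}

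On $\Gamma_\cS$ the operators $P_a$ commute with the operators $P'_b$ by (R2). All of them commute with left multiplication by $\Theta(\cF)$, and by (R3) they fix $\Theta(\cF)$. Applying $P_uP'_{u'}$ to (R4) gives the following.

\begin{observation}\label{obs:grow}
The elements $P_wP'_{w'}(y)\in\Gamma_\cS$ solve every system $\cS_n$, once $\Theta$ is applied to its coefficients.
\end{observation}

\subsection{Programming a skein presentation}

\begin{proposition}\label{prop:machine}
From an index of a recursively enumerable set $W\subset\cF\times\cF$ one can compute a skein presentation $\cS$ with the following properties.
\begin{enumerate}
\item For every $(\varphi,\psi)\in W$ there is $z\in\Gamma_\cS$ with $\Theta(\varphi)z=\Theta(\psi)$.
\item If $\psi(c)\in\varphi(c)E$ for all $(\varphi,\psi)\in W$, then $(E,c)$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
An {\it instruction} is one of the following operations on a column of four registers, where $x$ is any generator of $\cF$:
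$$\rho_4\leftarrow0,\qquad\rho_3\leftarrow\rho_1,\qquad\rho_3\leftarrow\rho_2,\qquad\rho_3\leftarrow x\rho_3,\qquad\rho_4\leftarrow\rho_4\pm\rho_3.$$
Doing nothing also counts as an instruction. These are finitely many $4\times4$ matrices of affine forms. Working one monomial at a time, we can write down for any $(\varphi,\psi)$ a product of instructions with last row $(\varphi,-\psi,0,0)$.

We write the configurations of a deterministic Turing machine over $\Sigma$ as $(w,q,w')$. Here $q$ is the state, the tape is $w$ followed by the reverse of $w'$, and the head scans the last letter of $w'$. The machine is then a finite set of rules $(u,q,u')\to(v,\hat q,v')$ with $|u|+|u'|=|v|+|v'|$. Such a rule sends $(wu,q,w'u')$ to $(wv,\hat q,w'v')$. At most one rule applies to a configuration, and none applies in the final state $\fin$. We attach an instruction to each rule.

Choose the machine to behave as follows when started in its initial state $\ini$.
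\begin{itemize}
\item It checks that the tape, read from the head, begins with $\vdash0^n\dashv$ for some $n$. From then on it stays within these two markers.
\item It decodes $n$ as a pair $(j,n')$ by a standard pairing function. It computes the $j$th pair $(\varphi,\psi)$ in the enumeration of $W$, and a product of instructions with last row $(\varphi,-\psi,0,0)$.
\item It passes through rules carrying these instructions, in order from left to right. All its other rules carry the identity matrix.
\item It restores the tape and the position of the head, and enters $\fin$.
\end{itemize}
If the check fails, or the computation does not finish in the available space, then it never enters $\fin$. Thus a run from $(w,\ini,w')$ that reaches the final state does so at $(w,\fin,w')$, and the product of its instructions has last row $(\varphi,-\psi,0,0)$ for some $(\varphi,\psi)\in W$. We call such a run {\it successful}. Since $n'$ may be arbitrarily large, every pair of $W$ comes from a successful run.

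Choose distinct words $\nu_1,\dots,\nu_{17}$ and $\nu_{q,i}$, for $q$ a state and $1\leqslant i\leqslant4$, all of the same length, which is at least $50$. Write $[w,q,w']$ for the column with entries $[w\nu_{q,i},w']$. Let $\cS$ consist of:
\begin{itemize}
\item[(S1)] $[u,q,u']-M[v,\hat q,v']=0$ for each rule $(u,q,u')\to(v,\hat q,v')$ with instruction $M$;
\item[(S2)] $[\nu_{\fin,2},\varnothing]=1$ and $[\nu_{\ini,4},\varnothing]=0$;
\item[(S3)] $[\nu_i,\varnothing]=x_i$ for $1\leqslant i\leqslant17$.
\end{itemize}

(1) Take a successful run for $(\varphi,\psi)$, with instructions $M_1,\dots,M_p$. The relations grown from (S1) give $[w,\ini,w']=M_1\cdots M_p[w,\fin,w']$. By the relations grown from (S2), the last coordinate of this equation reads $0=\varphi\,[w\nu_{\fin,1},w']-\psi$. Now apply Observation \ref{obs:grow}.

(2) We solve all the systems $\cS_n(c)$ at once. Put $[w,\fin,w']=(z,1,0,0)^{\mathsf T}$. Here $z$ solves $\varphi(c)z=\psi(c)$ if the run from $(w,\ini,w')$ is successful with pair $(\varphi,\psi)$, and $z=0$ otherwise. If the run from any other configuration reaches the final state, define its column by applying (S1) backwards along this run. If it does not, let its column be zero. Finally put $[w\nu_i,w']=c_i$ and set the remaining unknowns to zero.

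The names are distinct and have equal length, so no unknown is assigned twice. The relations grown from (S1), from (S3), and from the first relation of (S2) hold by construction. The last coordinate of $[w,\ini,w']$ is $\varphi(c)z-\psi(c)=0$ for a successful run and is $0$ otherwise.
\end{proof}

\section{The canonical model}\label{sec:model}

Fix a skein presentation $\cS$. We realise the operators $P_a$ and $P'_a$ as weighted averages over the children of a vertex in a tree.

\subsection{The tree}

Let $T$ be the set of cosets $b+\ell^n\Z$ with $b\in\Z[1/\ell]$ and $n\in\Z$. The {\it children} of such a vertex are the $\ell$ cosets of $\ell^{n+1}\Z$ that it contains. The affine maps $\tau:b\mapsto b+1$ and $s:b\mapsto\ell b$ generate the group $G=\Z[1/\ell]\rtimes\Z$, which acts faithfully and transitively on $T$. The children of the vertex $\Z$ are the $\tau^js\Z$ with $0\leqslant j<\ell$. We put $H=G\times G$ and $o=(\Z,\Z)\in T\times T$.

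The {\it digit} of $b+\ell^n\Z$, where $0\leqslant b<\ell^n$, is $\lfloor b/\ell^{n-1}\rfloor$. A vertex is {\it special} if its digit is $1,2,3$, or $4$, and is {\it ordinary} otherwise. So each vertex has four special children. The vertices $\ell^{-j}\Z$ are ordinary, and any finite subset of $T$ descends from one of them. The {\it height} $\hgt(u)$ is the distance from $u$ to its nearest ordinary ancestor, where $u$ counts as its own ancestor. We put $\hgt(u,u')=\hgt(u)+\hgt(u')$ and call a pair ordinary if it has height $0$. These notions are not $G$-invariant. They only serve to choose coordinates.

Let $K$ be the field generated over $k$ by elements $\omega_{a,u}$ and $\omega'_{a,u}$, for $a\in\Sigma$ and $u\in T$, subject only to
$$\sum_{u\text{ child of }v}\omega_{a,u}=\sum_{u\text{ child of }v}\omega'_{a,u}=1\qquad(a\in\Sigma,\ v\in T).$$
It is a purely transcendental extension $k(\xi)$, where $\xi$ consists of the generators whose vertex has non-zero digit. The first factor of $H$ permutes the $\omega_{a,u}$ and the second permutes the $\omega'_{a,u}$. This action is faithful. Moreover $K^H=k$, because a high power of $(s,s)$ moves any finite set of generators to an algebraically disjoint one.

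For a function $Y$ from $T\times T$ to a $K$-vector space put
$$(P_aY)(v,v')=\sum_{u\text{ child of }v}\omega_{a,u}Y(u,v'),$$
and define $P'_a$ likewise in the second variable, using $\omega'$. The $P_a$ commute with the $P'_b$, and all these operators fix the constant functions. The {\it coordinates} of $Y$ are the values $(P_wP'_{w'}Y)(v,v')$, where $(v,v')$ is ordinary and $w,w'\in\Sigma^*$. The {\it length} of such a coordinate is $|w|+|w'|$.

\begin{lemma}\label{lem:coordinates}
Passing from the values of $Y$ to its coordinates is an invertible $K$-linear change of variables. A value of $Y$ at a pair of height $h$ is a sum of at most $(\ell h+1)^2$ terms. Each term is a $K$-linear combination of coordinates taken at a single ordinary pair and having a single length $n\leqslant h$.
\end{lemma}

\begin{proof}
The change of variables is the tensor product of two changes of variables for functions on $T$, so we consider one of these. Let $u$ be special with parent $v$. The $4\times4$ matrix of the $\omega_{a,\hat u}$, with $\hat u$ a special child of $v$, has algebraically independent entries and is invertible. Hence $(P_wY)(u)$ is a $K$-linear combination of the $(P_{aw}Y)(v)$ and of the values of $P_wY$ at the ordinary children of $v$.

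By induction on the height, $Y(u)$ is a combination of coordinates $(P_wY)(v)$ at no more than $\ell\hgt(u)+1$ ordinary vertices $v$. All of these descend from the nearest ordinary ancestor of $u$. The length $|w|$ is the difference of the levels of $u$ and $v$, and is at most $\hgt(u)$. This gives the second assertion.

Now fix an ordinary vertex $v_0$ and $n\geqslant0$. Consider the coordinates $(P_wY)(v)$ with $v$ an ordinary descendant of $v_0$ at some distance $i\leqslant n$ and $|w|=n-i$. They are combinations of the $\ell^n$ values of $Y$ at the descendants of $v_0$ at distance $n$, and by the above they span these values. Their number is
$$4^n+\sum_{i=1}^n(\ell-4)\ell^{i-1}4^{n-i}=\ell^n.$$
So they form a basis of the same space. Letting $v_0$ and $n$ vary gives the first assertion.
\end{proof}

\subsection{The generic solution}\label{sec:generic}

Let $(E,c)$ be admissible and put $L=E(\xi)$. This division ring has centre $K$, and $H$ acts on it fixing $E$. Let $\mathcal A$ be the $K$-algebra generated by $L$ and symbols $\mathbf y(v,v')$, for $(v,v')\in T\times T$, subject to
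\begin{equation}\label{eq:everywhere}
\sum\gamma_{w,w'}(c)\,(P_wP'_{w'}\mathbf y)(v,v')=\gamma(c)
\end{equation}
for every relation (\ref{eq:skein}) of $\cS$ and {\it every} $(v,v')\in T\times T$. These relations are permuted by $H$. So $H$ acts on $\mathcal A$, with $g\cdot\mathbf y(v,v')=\mathbf y(g(v,v'))$.

We now change coordinates. The difference of the two sides of (\ref{eq:everywhere}) is a function of $(v,v')$. By Lemma \ref{lem:coordinates} it vanishes if and only if its coordinates do. Therefore $\mathcal A$ is generated by $L$ and the coordinates of $\mathbf y$, and the relations say exactly that, at each ordinary pair, the coordinates of length $n$ solve $\cS_n(c)$. These finite linear systems are consistent and involve disjoint sets of unknowns. Solving them gives
$$\mathcal A=L_K\la X\ra,$$
where $X$ consists of the free unknowns of all the systems. Since $\cS_0$ is empty, $X$ contains $\mathbf y(v,v')$ for each ordinary pair.

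Let $U$ be the free extension of $L$ by $X$. It depends only on $\mathcal A$, and the action of $H$ extends to it. Define
$$E^+=\Frac(U\rtimes H).$$
Let $c^+\in(E^+)^{17}$ assign to $\tau,\bar\tau,s,\bar s$ the elements $\tau,\tau^{-1},s,s^{-1}$ of the first factor of $H$, and to $\omega_a$ the element $\omega_{a,\Z}$. The primed variables are treated in the same way using the second factor, and $y$ is sent to $\mathbf y(o)$. We call $(E^+,c^+)$ the {\it canonical model} over $(E,c)$.

\begin{proposition}\label{prop:model}
Let $(E,c)$ be admissible.
\begin{enumerate}
\item $(E^+,c^+)$ is a marked division ring and $E\subset E^+$.
\item We have $\Theta(f)(c^+)=f(c)$ for all $f\in\cF$, and $c^+$ satisfies (R1)--(R4).
\item An element of $E$ that commutes with $y(c^+)$ lies in $k$.
\item If $E$ and the inclusion $\Delta\subset E$ are computable, then so are $E^+$ and the inclusion $E\subset E^+$, uniformly in $\cS$ and $(E,c)$.
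\end{enumerate}
\end{proposition}

\begin{proof}
(1) The centre of $U$ is $K$, so the centre of $E^+$ is $K^H=k$ by Lemma \ref{lem:skew}(1).

(2) Let $Y:T\times T\to U$ be $H$-equivariant. Then so is $P_aY$, and in $E^+$ we have
$$(P_aY)(o)=\sum_{j=0}^{\ell-1}\tau^js\,\omega_{a,\Z}\,Y(o)\,s^{-1}\tau^{-j}.$$
The same holds for $P'_a$. Taking $Y=1$ gives (R3). By induction, the polynomial $P_wP'_{w'}(y)$ takes the value $(P_wP'_{w'}\mathbf y)(o)$ at $c^+$. The relations $[\nu_i,\varnothing]=x_i$ now give $\Theta(x_i)(c^+)=c_i$, which proves the first assertion. Then (R4) is (\ref{eq:everywhere}) at $o$, while (R1) and (R2) are immediate.

(3) We have $\mathbf y(o)\in X$. If $e\in E$ commutes with it, then $e\ot1=1\ot e$ in $L\ot_KL$. Hence $e\in E\cap K=k$.

(4) The ring $L$ is computable, its centre $K$ is recursively enumerable, and $K$ and $[L:K]$ are infinite. Gaussian elimination and Lemma \ref{lem:coordinates} give an effective passage between $X$ and the symbols $\mathbf y(v,v')$. So $U$ is computable by Lemma \ref{lem:computable}, and the action of $H$ is computable. Hence $U\rtimes H$ is a computable Ore domain.
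\end{proof}

\section{Contraction}\label{sec:contraction}

\subsection{A distance between marked division rings}

A {\it pencil} is a matrix $A=A_0+\sum_{i=1}^{17}A_ix_i$, where $A_0$ has entries in $\Delta$ and the other $A_i$ have entries in $k$. Its {\it weight} is $|A|=\sum_{i\geqslant1}\rk A_i$. For marked division rings $(E,c)$ and $(\ti E,\ti c)$, let $\dist(c,\ti c)$ be the least $\delta\geqslant0$ such that
$$|\rk A(c)-\rk A(\ti c)|\leqslant\delta|A|\quad\text{for all pencils }A.$$
Both ranks are within $|A|$ of $\rk A_0$, so $\dist(c,\ti c)\leqslant2$. The triangle inequality is clear.

The same bound holds for more general matrices. Let $U$ and $\ti U$ be free extensions of $E(\xi)$ and $\ti E(\xi)$.

\begin{lemma}\label{lem:stable}
Let $A=A_0+\sum_iA_ix_i+\sum_jM_jz_j$, where the $z_j$ are free variables of both $U$ and $\ti U$. Suppose that $A_0$ has entries in $\Delta\ot_kK$ and the other matrices have entries in $K$. Then
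$$|\rk_UA(c)-\rk_{\ti U}A(\ti c)|\leqslant\dist(c,\ti c)\sum_{i\geqslant1}\rk_KA_i.$$
\end{lemma}

\begin{proof}
Suppose first that there are no $z_j$. After multiplying by a scalar, we may assume that the entries are polynomials in finitely many of the indeterminates $\xi$, say $e$ of them. Then $A(c)$ and $A(\ti c)$ are matrices over group rings of $\Z^e$. For finite $F\subset\Z^e$ the matrix $A_F$ is a pencil of weight $\sum_{i\geqslant1}\rk(A_i)_F$. Apply the definition of the distance to it, divide by $|F|$, and use Lemma \ref{lem:skew}(2) over $E$, $\ti E$, and $k$.

In general Lemma \ref{lem:min} expresses both ranks as minima over the same set of pairs $(P,Q)$. For each pair the first case applies to $P(A_0+\sum A_ix_i)Q$, and $\rk PA_iQ\leqslant\rk A_i$.
\end{proof}

\subsection{The main estimate}

Only $\mathbf y$ depends on $c$. At most pairs of vertices its value does not involve $c$ at all, and the pairs where it involves $c$ many times are exponentially rare.

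\begin{theorem}\label{theo:contraction}
If $(E,c)$ and $(\ti E,\ti c)$ are admissible for the same skein presentation, then
$$\dist(c^+,\ti c^+)\leqslant\tfrac12\dist(c,\ti c).$$
\end{theorem}

\begin{proof}
Put $\delta=\dist(c,\ti c)$. Call $n\geqslant0$ {\it good} if $n<50$ or $17m_n\delta<1$. Any number smaller than a good number is good.

\medskip{\bf Claim 1: For good $n$, the systems $\cS_n(c)$ and $\cS_n(\ti c)$ are solved by the same formula.}

For $n<50$ both systems are empty. Let $n\geqslant50$ be good. A pencil with $m_n$ columns has weight at most $17m_n$. Since ranks are integers, it has the same rank at $c$ and at $\ti c$.

Choose a maximal set of rows of the coefficient matrix of $\cS_n$ that are independent at $c$. Complete them with standard unit rows to an $m_n\times m_n$ pencil $B_n$ that is invertible at $c$. Then $B_n(\ti c)$ is invertible too, and the chosen rows are again a maximal independent set at $\ti c$. Both systems are consistent, so each is equivalent to the chosen subsystem. Their general solutions are therefore the values at $c$ and at $\ti c$ of
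$$B_n^{-1}\beta_n,$$
where the entries of the column $\beta_n$ are the right-hand sides of the chosen equations and the free unknowns. For $n<50$ we take $B_n$ to be the identity, and then neither $B_n$ nor $\beta_n$ involves the $x_i$. This proves the claim.

We use these free unknowns in both canonical models. Let $\mathbf y(u,u')$ be a value at a pair of good height $h$. By Lemma \ref{lem:coordinates} it is given in both models by the same sum of at most $(\ell h+1)^2$ terms of the form
\begin{equation}\label{eq:term}
\lambda B_n^{-1}\beta_n,\qquad n\leqslant h.
\end{equation}
Here $\lambda$ is a row over $K$, and the free unknowns in $\beta_n$ are those of some ordinary pair.

\medskip{\bf Claim 2: There is a left F{\o}lner sequence of $H$ in each member $F$ of which the proportion of $g\in F$ with $\hgt(g^{-1}o)=h$ is at most $(h+1)8^{-h}$.}

The sets $G_j=\{\tau^is^n:0\leqslant n<j,\ 0\leqslant i<\ell^{2j}\}$ form a right F{\o}lner sequence of $G$, since $\tau^is^n\tau=\tau^{i+\ell^n}s^n$. Take $F=(G_j\times G_j)^{-1}$. The vertex $\tau^is^n\Z=i+\ell^n\Z$ has height at least $p$ exactly when $p\leqslant n$ and the base-$\ell$ digits of $i$ in the positions $n-1,\dots,n-p$ all lie in $\{1,2,3,4\}$. This happens for a proportion at most $(4/\ell)^p=8^{-p}$ of $G_j$. There are $h+1$ ways to split $h$ between the two trees, and the claim follows.

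Now fix a pencil $A$ and let $\rho\leqslant|A|$ be the rank of its coefficient $A_{17}$ of $y$. For $F$ as in Claim 2, let $F_h$ be the set of $g\in F$ with $\hgt(g^{-1}o)=h$.

\medskip{\bf Claim 3: We have}
$$|\rk A(c^+)_F-\rk A(\ti c^+)_F|\leqslant\delta\rho\sum_{h\geqslant50}17m_h(\ell h+1)^2|F_h|.$$

In both models the compressed matrix is
$$C+\sum_{g\in F}(A_{17}\ot e_{gg})\,\mathbf y(g^{-1}o),$$
where $e_{gg}$ is a matrix unit and $C$ is the same matrix over $\Delta\ot_kK$. First delete the summands with $g\in F_h$ and $h$ not good. Each of them has rank at most $\rho$. So each deletion changes the difference of the two ranks by at most $2\rho\leqslant2\rho\cdot17m_h\delta$, which is within the amount allowed for $g$ in the claim.

In the remaining summands substitute (\ref{eq:term}). Factor $A_{17}\ot e_{gg}=A'A''$ over $k$ with inner dimension $\rho$. Each term becomes
$$A'(I_\rho\ot\lambda)\cdot(I_\rho\ot B_n)^{-1}\cdot(I_\rho\ot\beta_n)A''.$$
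Collecting the terms, the matrix takes the form $C+\Lambda\mathbf B^{-1}\mathbf b$. Here $\Lambda$ has entries in $K$, the matrix $\mathbf B$ is block diagonal with one block $I_\rho\ot B_n$ for each term, and $\mathbf b$ is the corresponding column of blocks. In both models
$$\rk\begin{pmatrix}\mathbf B&\mathbf b\\-\Lambda&C\end{pmatrix}=\operatorname{size}(\mathbf B)+\rk(C+\Lambda\mathbf B^{-1}\mathbf b).$$
Lemma \ref{lem:stable} applies to the matrix on the left. The $x_i$ occur only in the rows of the blocks with $n\geqslant50$. An element of $F_h$ contributes no such row if $h<50$, and at most $\rho m_h(\ell h+1)^2$ such rows otherwise. The coefficient of each of the seventeen $x_i$ has rank at most the number of these rows. This proves the claim.

We can now finish the proof. Divide by $|F|$ and apply Claim 2 and Lemma \ref{lem:skew}(2). Since $m_h=(h+1)4^h$ we obtain
$$|\rk A(c^+)-\rk A(\ti c^+)|\leqslant\delta|A|\sum_{h\geqslant50}17(h+1)^2(32h+1)^22^{-h}.$$
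The first term of the series is less than $10^{-3}$ and the ratio of consecutive terms is less than $2/3$. So its sum is less than $1/2$.
\end{proof}

\section{Faithfulness and simplicity}\label{sec:faithful}

\subsection{The tower of canonical models}

Let $E_0=\Frac(\Delta(\xi_i:i\in\Z)\rtimes\Z)$, where $\Z$ shifts the indeterminates, and let $c^{(0)}=(0,\dots,0)$. By Lemma \ref{lem:skew}(1) this is a marked division ring, and it is computable. Given a skein presentation, define
$$(E_{n+1},c^{(n+1)})=(E_n^+,(c^{(n)})^+)$$
for as long as $(E_n,c^{(n)})$ is admissible. By Proposition \ref{prop:model}(4) there is a single algorithm which, given $\cS$, $n$, and $f\in\cF$, decides whether $f(c^{(n)})=0$, provided that $c^{(n)}$ is defined. We make no assumption on its behaviour otherwise.

Linearisation associates to each $f\in\cF$ a square pencil $A_f$ such that $A_f(c)$ is invertible if and only if $f(c)\neq0$. Let $D(f)$ be the least $D\geqslant0$ with $2^D>|A_f|$. It is computable from $f$ and does not depend on $\cS$.

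\begin{lemma}\label{lem:settle}
Let $n>D(f)$ and suppose that $c^{(n)}$ is defined. Then $f(c^{(n)})=0$ if and only if $f(c^{(D(f)+1)})=0$.
\end{lemma}

\begin{proof}
Theorem \ref{theo:contraction} gives $\dist(c^{(j)},c^{(j+1)})\leqslant2^{1-j}$ for $j<n$. Hence for $D(f)<j<n$ the ranks of $A_f$ at $c^{(j)}$ and at $c^{(j+1)}$ differ by at most $2^{-D(f)}|A_f|<1$. So they are equal.
\end{proof}

Put $\sigma_D=\Theta^D(\tau\bar\tau)$. We have $\Theta(f)(c^{(n)})=f(c^{(n-1)})$ for $n\geqslant1$. We also have $\Theta(f)(c^{(0)})=f(c^{(0)})$, since every monomial of $\Theta(x_i)$ contains $y$. Therefore
\begin{equation}\label{eq:sigma}
\sigma_D(c^{(n)})=\begin{cases}1&\text{if }n>D,\\0&\text{if }n\leqslant D.\end{cases}
\end{equation}
We use this factor to switch off an equation on the floors of the tower that are too low to satisfy it.

\begin{proposition}\label{prop:fixed}
There is a skein presentation $\cS$ whose tower is infinite and such that, for every $f\in\cF$, one of the following holds.
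\begin{enumerate}
\item $f(c^{(n)})=0$ for all large $n$, and $\Theta(f\sigma_{D(f)})=0$ in $\Gamma_\cS$.
\item $f(c^{(n)})\neq0$ for all large $n$, and $\Theta(f)z=\Theta(\sigma_{D(f)})$ for some $z\in\Gamma_\cS$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W_e\subset\cF\times\cF$ be the recursively enumerable set with index $e$, and let $\cS^e$ be the presentation computed from $e$ in Proposition \ref{prop:machine}. We enumerate a second set $W'_e$ as follows. For all $f\in\cF$ in parallel, run the above algorithm on $(\cS^e,D(f)+1,f)$. If it answers ``zero'', output $(0,f\sigma_{D(f)})$. If it answers ``non-zero'', output $(f,\sigma_{D(f)})$.

An index of $W'_e$ is a total computable function of $e$. By Kleene's recursion theorem there is $e$ with $W_e=W'_e$. Put $\cS=\cS^e$.

Suppose that $c^{(0)},\dots,c^{(n)}$ are defined. We show that $c^{(n)}$ is admissible by checking the hypothesis of Proposition \ref{prop:machine}(2). Let $(\varphi,\psi)\in W_e$ be a pair that was output for $f$.
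\begin{itemize}
\item If $n\leqslant D(f)$, then $\psi(c^{(n)})=0$ by (\ref{eq:sigma}), whatever the algorithm answered.
\item If $n>D(f)$, then $c^{(D(f)+1)}$ is defined, so the answer was correct. By Lemma \ref{lem:settle} it is also correct for $c^{(n)}$. Hence $\psi(c^{(n)})=0$ if the answer was ``zero'', and $\varphi(c^{(n)})\neq0$ otherwise.
\end{itemize}
In each case $\psi(c^{(n)})\in\varphi(c^{(n)})E_n$. By induction the tower is infinite.

It follows that the algorithm halts with the correct answer for every $f$. We conclude by Lemma \ref{lem:settle} and Proposition \ref{prop:machine}(1).
\end{proof}

\subsection{The canonical representation is faithful}

Fix $\cS$ as in Proposition \ref{prop:fixed}. Let $R$ be the ring generated by $\Gamma_\cS$, $t$, and $t^{-1}$, subject to
\begin{itemize}
\item[(R5)] $tt^{-1}=t^{-1}t=1$, \ $td_j=d_jt$, \ and \ $tx_i=\Theta(x_i)t$ for all $i,j$.
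\end{itemize}
This ring is finitely presented. In it we have $tft^{-1}=\Theta(f)$ for all $f\in\cF$.

On the other hand, consider the proper ideal
$$I=\{f\in\cF:f(c^{(n)})=0\text{ for all large }n\}$$
and put $\Gamma=\cF/I$. By Proposition \ref{prop:model}(2), the relations (R1)--(R4) hold in $\Gamma$ and $\Theta^{-1}(I)=I$. So $\Theta$ induces an injective endomorphism $\theta$ of $\Gamma$. It extends to an automorphism of the direct limit $N=\bigcup_{j\geqslant0}\theta^{-j}(\Gamma)$. We obtain a surjective morphism
$$\pi:R\to N[t^{\pm1};\theta],$$
which we call the {\it canonical representation}.

\begin{theorem}\label{theo:faithful}
The morphism $\pi$ is an isomorphism and $N$ is a division ring.
\end{theorem}

\begin{proof}
In $R$ we have $\sigma_D=t^D\tau\bar\tau t^{-D}=1$. Let $\Gamma_R$ be the image of $\cF$ in $R$. If $f\in I$, then $tft^{-1}=0$ in $R$ by Proposition \ref{prop:fixed}(1), so $f=0$ in $R$. Hence $\pi$ maps $\Gamma_R$ isomorphically onto $\Gamma$. It therefore maps the increasing union $N_R=\bigcup_{j\geqslant0}t^{-j}\Gamma_Rt^j$ isomorphically onto $N$. As $R=\sum_{i\in\Z}N_Rt^i$, the morphism $\pi$ is injective.

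If $f\notin I$, then $\theta(f)$ has a right inverse in $\Gamma$ by Proposition \ref{prop:fixed}(2). Applying powers of $\theta$, every non-zero element of $N$ has a right inverse. Thus $N$ is a division ring.
\end{proof}

\subsection{Faithfulness implies simplicity}

\begin{theorem}\label{theo:simple}
The ring $R=N[t^{\pm1};\theta]$ is a simple principal ideal domain. The fixed division ring $N^\theta$ contains $\Delta$, and $Z(R)=k$.
\end{theorem}

\begin{proof}
A skew Laurent polynomial ring over a division ring is a principal ideal domain. If no positive power of $\theta$ is inner, then it is simple and its centre is $Z(N)\cap N^\theta$, see \cite[Chapter 1]{MR}.

\medskip{\bf Claim 1: No positive power of $\theta$ is inner.}

Suppose that $\theta^j$ is conjugation by $g\in N$, where $j\geqslant1$. Then it is also conjugation by $\theta^n(g)$ for every $n$, so we may assume $g\in\theta(\Gamma)$. By (R2) the subring $\theta(\Gamma)$ commutes with $\tau$ and $s$. Hence $\tau=g\tau g^{-1}=\theta^j(\tau)$ lies in $\theta(\Gamma)$ and so commutes with $s$. But $s\tau\neq\tau s$ in $E_n$ for all $n\geqslant1$, a contradiction.

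\medskip{\bf Claim 2: We have $\Delta\subset N^\theta$ and $Z(N)\cap N^\theta=k$.}

Every $z\in N^\theta$ lies in $\Gamma$, because $z=\theta^j(z)$ for all $j$. Let $f\in\cF$ represent it. Then $\Theta(f)-f\in I$, so the sequence $f(c^{(n)})$ is eventually constant in $\bigcup_nE_n$. Taking its eventual value defines an embedding of division rings $\iota:N^\theta\to\bigcup_nE_n$ with $\iota(d_j)=d_j$. Hence $\iota$ identifies the division subring of $N^\theta$ generated by the $d_j$ with $\Delta$.

If $\iota(z)\in k$, then $z$ commutes with $\Gamma$, because $k$ is central in every $E_n$. Being fixed by $\theta$, it commutes with $N$. Conversely, if $z\in N^\theta$ commutes with $y$, then $\iota(z)$ commutes with $y(c^{(n)})$ for all large $n$. So $\iota(z)\in k$ by Proposition \ref{prop:model}(3).
\end{proof}

\subsection{The converse}\label{sec:converse}

\begin{proof}[Proof of Theorem \ref{main}]
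Theorems \ref{theo:faithful} and \ref{theo:simple} give $(1)\Rightarrow(3)$ together with the last assertions, and $(3)\Rightarrow(2)$ is trivial.

Assume that $\Delta$ is a subring of a finitely presented ring, and represent the generators of $\Delta$ by polynomials in the generators of that ring. The equalities between such polynomials are recursively enumerable. Given a polynomial $f$ representing an element of $\Delta$, search simultaneously for a derivation of $f=0$ and for a polynomial $f'$ with a derivation of $ff'=1$. Exactly one search succeeds, and in the second case $f'$ represents the inverse of $f$. Applying this to subexpressions in turn solves the word problem of $\Delta$. This proves $(2)\Rightarrow(1)$.
\end{proof}

\section{Examples: base change and the Nullstellensatz}\label{sec:examples}

We need two elementary facts. The second is the standard obstruction to being stably noetherian, compare \cite{RS}.

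\begin{lemma}\label{lem:base}
Let $k$ be a central subfield of a ring $R$.
\begin{enumerate}
\item If $k$ is a finitely generated field and $R$ is finitely presented as a ring, then $R$ is finitely presented as a $k$-algebra.
\item Let $k\subset F\subset R$ be a commutative subfield that is not finitely generated over $k$. Then $R\ot_kK$ is neither left nor right noetherian for any field extension $K$ of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Read the ring presentation of $R$ as a presentation of a $k$-algebra. Add relations identifying each of finitely many field generators of $k$ with a polynomial that represents it in $R$. The resulting algebra receives two morphisms from $k$, one through the scalars and one through $R$. They agree on field generators and hence are equal. So this algebra is $R$.

(2) Choose fields $k\subsetneq F_1\subsetneq F_2\subsetneq\cdots$ inside $F$, and let $J_i$ be the kernel of $F\ot_kK\to F\ot_{F_i}K$. If $u\in F_{i+1}\setminus F_i$, then $u\ot1-1\ot u$ lies in $J_{i+1}\setminus J_i$. So the $J_i$ increase strictly. The ring $R\ot_kK$ is free on either side over $F\ot_kK$. Hence the $J_i$ generate strictly increasing chains of left ideals and of right ideals.
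\end{proof}

\subsection{Central simple examples}

\begin{proof}[Proof of Corollary \ref{cor:noetherian}]
Let $F=k(u_i:i\in\Z)$ and $\Delta=\Frac(F\rtimes\Z)$, where $\Z$ shifts the indeterminates. This division ring is generated by $u_0$, the shift, and finitely many generators of $k$. It is computable, since finitely generated fields are, and it has centre $k$ by Lemma \ref{lem:skew}(1).

Let $R=N[t^{\pm1};\theta]$ be given by Theorem \ref{main}. It has centre $k$, and it is a finitely presented $k$-algebra by Lemma \ref{lem:base}(1). Any extension of $k$ of infinite transcendence degree contains a copy of $F$, so item (1) follows from Lemma \ref{lem:base}(2).

For item (2), make $N$ a left $R$-module by letting $N$ act by left multiplication and $t$ by $\theta$. This module is simple because $N$ is a division ring. Since $\theta(u_0)=u_0$, right multiplication by $u_0$ is an endomorphism, and it is transcendental over $k$.
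\end{proof}

\subsection{Large centres}

The next construction adapts Hall's finitely generated groups with large centre \cite{Hal}.

\begin{proof}[Proof of Corollary \ref{cor:centre}]
Let $F$ be a computable field and let $q_1,q_2,\dots$ be a computable enumeration of $F\setminus\{0\}$, with repetitions allowed. Consider the quantum torus over $F$ with generators $u_i^{\pm1}$, $i\in\Z$, and relations
$$u_ju_i=q_{j-i}u_iu_j\qquad(i<j).$$
It is a computable Ore domain and admits the automorphism $u_i\mapsto u_{i+1}$. Let $\Delta$ be the division ring of fractions of the corresponding skew Laurent ring. Then $\Delta$ is computable and $F\subset Z(\Delta)$. Moreover $\Delta$ is generated as a division ring by $u_0$ and the shift, because $q_j=u_ju_0u_j^{-1}u_0^{-1}$. The first assertion follows from Theorem \ref{main}. For the second take $F=\overline\Q$ and apply Lemma \ref{lem:base} with $k=\Q$.
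\end{proof}

\begin{thebibliography}{99}

\bibitem{Bel} J.~P.~Bell, {\it Noetherian algebras over algebraically closed fields}, J. Algebra 310 (2007).

\bibitem{BH} W.~W.~Boone and G.~Higman, {\it An algebraic characterization of groups with soluble word problem}, J. Austral. Math. Soc. 18 (1974).

\bibitem{Bro} A.~Brothier, {\it Forest-skein groups I: between Vaughan Jones' subfactors and Richard Thompson's groups}, arXiv preprint (2022).

\bibitem{BS} A.~Brothier and R.~Seelig, {\it Forest-skein groups III: simplicity}, arXiv preprint (2024).

\bibitem{Coh1} P.~M.~Cohn, {\it Skew fields: theory of general division rings}, Cambridge University Press, 1995.

\bibitem{Coh2} P.~M.~Cohn, {\it Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem{DRS} B.~Durand, A.~Romashchenko, and A.~Shen, {\it Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012).

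\bibitem{Ele} G.~Elek, {\it The rank of finitely generated modules over group algebras}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem{FR} M.~Fortin and C.~Reutenauer, {\it Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. 52 (2004).

\bibitem{GL} K.~R.~Goodearl and E.~S.~Letzter, {\it Skew fields not finitely generated as algebras}, arXiv:2604.18480.

\bibitem{GW} K.~R.~Goodearl and R.~B.~Warfield, Jr., {\it An introduction to noncommutative noetherian rings}, second edition, Cambridge University Press, 2004.

\bibitem{Hal} P.~Hall, {\it Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) 4 (1954).

\bibitem{Hig} G.~Higman, {\it Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961).

\bibitem{Kha} O.~G.~Kharlampovich, {\it A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).

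\bibitem{MR} J.~C.~McConnell and J.~C.~Robson, {\it Noncommutative noetherian rings}, revised edition, American Mathematical Society, 2001.

\bibitem{OS} A.~Yu.~Ol'shanskii and M.~V.~Sapir, {\it Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 96 (2002).

\bibitem{OAI1} OpenAI, {\it Finite algebraic envelopes and the Boone--Higman conjecture}, preprint, github.com/openai/math (2026).

\bibitem{OAI2} OpenAI, {\it A counterexample to Kurosh's division-ring problem}, preprint, github.com/openai/math (2026).

\bibitem{RS} R.~Resco and L.~W.~Small, {\it Affine noetherian algebras and extensions of the base field}, Bull. London Math. Soc. 25 (1993).

\bibitem{Rog1} D.~Rogalski, {\it Generic noncommutative surfaces}, Adv. Math. 184 (2004).

\bibitem{Rog2} D.~Rogalski, {\it Stably noetherian algebras of polynomial growth}, arXiv preprint (2018).

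\end{thebibliography}

\end{document}
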